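\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Finite time blow-up for the energy-supercritical, defocusing Hartree equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\gamma\ge24$ and all sufficiently large $n$, we construct a solution of the defocusing Hartree equation in $\R^n$ with kernel $|x|^{-\gamma}$ which starts from $H^\infty$ data and blows up in finite time. The singularity forms at one point, at the self-similar rate up to logarithms. The solution is a non-radial cascade of wave packets, in which each generation accelerates part of its mass and uses it to compress later generations. The main ingredients are the confinement of packets by repulsive forces through alternating gradient focusing, and a general position argument which keeps all packets apart up to the blow-up time.
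\end{abstract}

\section{Introduction}

We are concerned with the Cauchy problem
\begin{equation}\label{eq}
iu_t+\Delta u=(|x|^{-\gamma}*|u|^2)u,\qquad u(0)=u_0,\qquad x\in\R^n,
\end{equation}
where $2<\gamma<n$. The flow conserves the mass $\|u\|_2^2$ and the energy
\[
\frac12\|\nabla u\|_2^2+\frac14\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|^\gamma}\,dxdy .
\]
It commutes with the scaling $u\mapsto\lambda^{(n+2-\gamma)/2}u(\lambda^2t,\lambda x)$, which preserves $\dot H^{s_c}$ for $s_c=\frac\gamma2-1$. Hence \eqref{eq} is energy-critical for $\gamma=4$ and energy-supercritical for $\gamma>4$. Every $u_0\in H^\infty=\bigcap_mH^m$ generates a unique maximal solution; see \cite{MXZa} for the local and small data theory.

For $\gamma=4$, Miao, Xu and Zhao proved that finite energy solutions are global and scatter, first for radial data \cite{MXZb} and then in general \cite{MXZc}, by the method of \cite{CKSTT}. See \cite{LMZ} for the focusing problem and \cite{MMRZ} for the mass-critical one. For $\gamma>4$ the conservation laws do not control the critical norm, and the basic question is whether repulsion still prevents singularities.

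For the equation with a local nonlinearity, global regularity was conjectured by Bourgain \cite{B}. Tao \cite{Ta} obtained blow-up for certain forced defocusing systems. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} disproved the conjecture by means of imploding solutions of the compressible Euler equations, and \cite{CGSS} treats non-radial perturbations. Self-similar blow-up was found recently in \cite{BCGS,O}. The local form of the nonlinearity reduces a radial profile equation to an ODE. There is no such reduction for a general Riesz kernel, and we know of no published blow-up result for \eqref{eq}.

When $n$ is large compared with $\gamma$, there is a further obstacle. The kernel is superharmonic for $\gamma\le n-2$. The potential $|x|^{-\gamma}*|u|^2$ then has no wells, and if it is radial it pushes all mass outward.

We overcome this with time dependent, non-radial potentials. The solution is a sum of generations $k\to\infty$, living at scales about $2^{-k}$. Each generation is made of \emph{guns}. A gun consists of many slow wave packets, the \emph{drivers}, whose potential traps and accelerates one light packet, the \emph{bullet}. The bullets pass close to later generations, and their potential compresses those generations to the scale at which their own guns operate. Since the bullets are fast, they can act at a scale smaller by a large factor $G$. This reduces the mass needed by $G^{2-\gamma}$, whereas the losses are essentially powers of $G$ independent of $\gamma$. So the process sustains itself once $\gamma$ exceeds an absolute constant. Generation $k$ starts at frequency $2^{o(k)}$ with exponentially small mass, and this makes the data smooth.

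The idea of blow-up through a self-replicating machine is due to Tao \cite{Tb}. Cascades of separated pieces were used for the Euler equations by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}, and a cascade of wave--particle resonances appears in \cite{HWX}. Alternating gradient focusing and acceleration in a moving well come from accelerator physics \cite{CS}. Solving for the remainder backward from the singular time goes back to Merle \cite{Me}.

Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma\ge24$ and $n\ge n_0(\gamma)$. There is $u_0\in H^\infty(\R^n)$ whose solution $u\in C([0,T_*);H^\infty)$ of \eqref{eq} blows up at a time $T_*<\infty$. For every $s>s_c$ and $t$ close to $T_*$,
\begin{equation}\label{rate}
|\log(T_*-t)|^{-C_s}\le(T_*-t)^{\frac{s-s_c}2}\|u(t)\|_{\dot H^s}\le|\log(T_*-t)|^{C_s}.
\end{equation}
The upper bound also holds for $s=s_c$. Every spatial derivative of $u$ stays bounded outside any neighborhood of the origin.
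\end{theorem}

Rescaling gives at once:

\begin{corollary}
For such $\gamma,n$ and any $s<s_c$, there are blow-up data in $H^\infty$ with arbitrarily small $H^s$ norm, mass and energy.
\end{corollary}

\begin{remark}
The point of the bound $24$ is that it does not depend on $n$. It comes from the count \eqref{mass}, and we do not expect it to be sharp. We prove nothing for $4<\gamma<24$ or for $n<n_0(\gamma)$, and we make no claim of stability.
\end{remark}

We now fix notation. Put $W=|x|^{-\gamma}$ and $p=-i\nabla$, and let $P_{\le1}$ be the usual smooth frequency cutoff. After a change of constants, \eqref{eq} reads
\begin{equation}\label{eq2}
iu_t+\tfrac12\Delta u=(W*|u|^2)u,
\end{equation}
and we place the singularity at $(t,x)=(0,0)$. Estimates concern a large integer $k$. We write $X\lesssim Y$ for $X\le C(\log k)^CY$, where $C$ may depend on $n$, $\gamma$ and orders of differentiation. We write $X\la Y$ for $X\lesssim k^CY$, where $C$ depends only on $\gamma$, and not on $n$ or on the exponent $C_1$ in \eqref{par}. A quantity is \emph{negligible} if it is $O(e^{-Nk})$ for every $N$.

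Section 2 contains two elementary lemmas. Section 3 describes the construction and reduces Theorem \ref{main} to five propositions, which are proved in Sections 4--8.

\section{Charged lines and alternating gradient focusing}

In $\R^d$ let $K_i=2e_i\otimes e_i-I$. A potential with this Hessian focuses in one direction and defocuses in the others.

\begin{lemma}[Charged lines]\label{lines}
Let $\gamma'>0$, $M\ge2$ and $d>M+\gamma'+3$. There are finitely many lines $b_l+\R e_{i(l)}$, not through $0$, whose potentials $\Phi_l=\operatorname{dist}(\cdot,b_l+\R e_{i(l)})^{-\gamma'}$ have two properties. Their $M$-jets at $0$ span all $M$-jets. Moreover, each $(0,K_i)$ is a combination of the pairs $(\nabla\Phi_l(0),\nabla^2\Phi_l(0))$ with strictly positive coefficients. Both properties persist under small perturbations of the jets and of $(0,K_i)$.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the projection onto $e_j^\perp$. The line $b+\R e_j$, with $b\perp e_j$ and $|b|=1$, gives the pair $\gamma'(b,(\gamma'+2)b\otimes b-\pi_j)$. These pairs span $\R^d\times\mathrm{Sym}_d$. An even measure in $b$ with second moment $\Sigma$ gives $\gamma'(0,(\gamma'+2)\Sigma-(\operatorname{tr}\Sigma)\pi_j)$. The choices
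\[
\Sigma=\frac{\pi_j}{d-\gamma'-3}\quad(j=i),\qquad
\Sigma=\frac1{\gamma'+2}\Big(2e_i\otimes e_i+\frac{\gamma'\pi_j}{d-\gamma'-3}\Big)\quad(j\ne i)
\]
give the matrices $-\pi_i$ and $2e_i\otimes e_i-\pi_j$, whose sum is $(d-1)K_i$. Each $\Sigma$ is positive definite on $e_j^\perp$, so the measures may have full support. Hence $(0,K_i)$ is interior to the convex cone generated by the lines, and so to that of a finite subfamily. It is then a strictly positive combination of any larger finite family.

Suppose a polynomial $\mathfrak p(\partial)$ of degree at most $M$ annihilates at $0$ the potentials of all lines parallel to the axes. Then its restriction to $e_j^\perp$ annihilates $|y|^{-\gamma'}$ on $\R^{d-1}\setminus0$, and also in distributions, since $M+\gamma'<d-1$. By the Fourier transform this restriction vanishes. Thus $\xi_1\cdots\xi_d$ divides $\mathfrak p$, and $\mathfrak p=0$. So finitely many lines span the jets. The last assertion follows by using a right inverse.
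\end{proof}

\begin{lemma}[Alternating gradients]\label{hill}
Let $d\ge3$. There are smooth positive $1$-periodic functions $a_i$ and numbers $S_0,S_1>0$ such that $K^S(t)=S\sum_ia_i(t)K_i$ has the following properties.
\begin{enumerate}
\item[(i)] $H''=-K^{S_0}H$ has a positive diagonal $1$-periodic solution.
\item[(ii)] The $d$ scalar equations in $y''=-K^{S_1}y$ have monodromies conjugate in $SL_2(\R)$ to the rotation by one angle $\vartheta$, and $|e^{il\vartheta}-1|\ge cl^{-2}$ for all $l\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a_i(t)=a_0(t-i/d)$ with $\sum_{i=1}^da_i=1$ and $\max a_0>\frac12$. The scalar equations are translates of $(-\partial_t^2+S(1-2a_0))y=0$. The lowest periodic eigenvalue of this operator is concave in $S$ and vanishes at $S=0$. It is positive for small $S$, since $\int_0^1(1-2a_0)>0$, and negative for large $S$. At its positive zero $S_0$, the ground state gives (i). For $S$ slightly larger, $0$ lies between the lowest periodic and antiperiodic eigenvalues, so the monodromy is elliptic \cite{MW}. Its angle is continuous and tends to $0$ as $S\downarrow S_0$. It therefore takes a Diophantine value.
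\end{proof}

\section{Overview of the construction}

\subsection{Zeroth stage: Parameters and generations}

To generation $k$ we attach the parameters
\begin{equation}\label{par}
\begin{gathered}
\Lambda=k^{10},\quad r=k^{100},\quad\Gamma=k^{C_1},\quad L=\Gamma^{101},\quad G=\Gamma^{66},\quad\nu=\Gamma^{34},\\
w=L^2,\quad\mu=\nu Gw=L^3/\Gamma,\quad P=\mu L=w^2/\Gamma,\quad T=L^5,\\
a=\Lambda wT,\quad A=r^3a,\quad D=r^4a .
\end{gathered}
\end{equation}
Here $w$ and $\mu$ will be the speeds of drivers and bullets, and $P$ the duration of a shot. The generation will have size $a$ and lie at distance $D$ from the origin. It will be compressed by bullets passing at distance $A$.

We first choose $C_1=C_1(\gamma)$ so that $\Gamma^{1/4}$ exceeds all the factors $k^C$ hidden in $\la$. We then take $n$ large, and finally a large integer $j_0$. No implicit constant depends on $j_0$. A quantity is \emph{polynomial} if it is at most $L^{C(\gamma)}$.

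The generations are indexed by $k\ge j_0/2$. Generation $k$ has the unit of length $\lambda_k=2^{-k}T^{-1/2}$, the unit of time $\lambda_k^2$ and the unit of mass $\lambda_k^{\gamma-2}$. Equation \eqref{eq2} is the same in these units, and \emph{we use them unless we say otherwise}. Put
\[
\beta(t)=(1-t/T)^{1/2},\qquad t_1=-T/r^2 .
\]
In the original units, put $t_0=-4^{-j_0}$ and $J_j=[-4^{-j},-4^{-j-1})$. Generation $k$ is present on
\[
I_k=\big[\max\{-4^{-k/\log k},\min(t_0,\lambda_k^2t_1)\},\,0\big].
\]
It is compressed on the part $I_k^c\subset[t_0,0)$ of $I_k$ which precedes $t_1$. In its own units, $\int_{I_k}\beta^{-2}dt\lesssim kT$.

Choose unit vectors $\theta_k$, in a small fixed cap about $e_{k\bmod n}$, such that
\begin{equation}\label{dir}
|x\theta_k+x'\theta_{k'}+x''\theta_{k''}|\ge k^{-1}(|x|+|x'|+|x''|)\qquad(k<k'<k''\le k^2)
\end{equation}
for all real $x,x',x''$. A random choice works, since one triple fails with probability $O(k^{2-n})$.

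Let $H$ be given by Lemma \ref{hill} with $d=n$. For $t\le t_1$ set
\[
X(t)=D\beta\theta_k,\qquad B(t)=\beta H(2r\log\beta),
\]
and continue both as $C^1$ functions which are affine on $[t_1,0]$. The entries of the diagonal matrix $B$ are comparable to $\beta$. Define
\[
Q(t,x)=-\ddot X\cdot(x-X)-\tfrac12\ddot BB^{-1}(x-X)\cdot(x-X).
\]
Then $Q=0$ for $t>t_1$, while for $t<t_1$
\begin{equation}\label{Q}
Q(t,X+A\beta\eta)=\Big(\frac{rA}{T\beta}\Big)^2\Big[\frac12K^{S_0}(2r\log\beta)\eta\cdot\eta+\frac{|\eta|^2}{8r^2}+\frac{\theta_k\cdot\eta}{4r}\Big].
\end{equation}
The solutions of $\ddot x=-\nabla Q$ are $X+B\big(y_0+(\int^tB^{-2})p_0\big)$. Among them are the paths $x_Y=X+aBY$, $|Y|\le1$, which will carry the guns.

\subsection{First stage: A classical design}

We specify particles $\alpha$ with masses $m_\alpha$ and prescribed paths $x_\alpha(t)$. All random variables below are independent and uniform.

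\emph{Trains.} Take the lines of Lemma \ref{lines} with $(d,\gamma',M)=(n,\gamma-1,2)$. A \emph{train} is a triple $(k',j,l)$ with $J_j\cap I^c_{k'}\ne\emptyset$. Its task is to imitate the $l$-th line near its \emph{target}, generation $k'$, during $J_j$. It belongs to the largest generation $k\equiv i(l)\pmod n$ with $2^kG_k\le2^j$. Then $k<k'\lesssim k$, and generation $k$ has $\lesssim k$ trains. In its units $|J_j|\sim T/G^2$. Let $X'(t)$ and $A'(t)$ be the quantities $X$ and $A\beta$ of the target in these units. On $J_j$ we have $A/G\lesssim A'\lesssim rA/G$ and $|X'|\sim rA'$.

The train consists of $q$ guns, with $q$ fixed below. For each gun pick $Y$ in the unit ball, $t_*\in J_j$, and $b$ in a small fixed ball about $b_l$. Put $x_*=X'(t_*)+A'(t_*)b$, and define a unit vector $\mathbf e$ and a time $t_e<t_*$ by
\[
x_*-x_Y(t_*)=\mu(t_*-t_e)\mathbf e .
\]
Thus $|t_e|\sim D/\mu$ and $|t_e|+2P\le TL^{-1/2}$. For $t\ge t_e$ the bullet is called \emph{fired}, and its path is
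\[
x_Y(t)+\mu(t-t_e)\mathbf e=x_*+(t-t_*)v,\qquad v=\dot x_Y+\mu\mathbf e .
\]
All other particles are called \emph{slow}. With $\mathbf e_Y=x_Y(0)/|x_Y(0)|=\theta_k+O(r^{-4})$, we have $|\dot x_Y|\la w$ and $|v/\mu+\mathbf e_Y|\la1/\nu$.

The function $\tilde\Phi_l(\eta)=\mathbb E\int W(\eta-b+\sigma\mathbf e_Y)\,d\sigma$ is close to a fixed multiple of $\Phi_l$ near $0$. So Lemma \ref{lines} gives $c_l(t)\sim1$, with $|\dot c_l|\la|t|^{-1}$, such that $\sum_lc_l\tilde\Phi_l$ has the same gradient and Hessian at $0$ as the bracket in \eqref{Q} for the target. Define the flux
\[
\mathsf f(t)=\mu A'(t)^{\gamma-3}\big(r_{k'}A_{k'}^2/T_{k'}\big)^2c_l(t)\,1_{J_j\cap I^c_{k'}}(t),
\]
and put
\[
\mathfrak m=|J_j|\sup\mathsf f\la\nu w^2a^2(a/G)^{\gamma-2},\qquad q=L^{30}+\lceil\Gamma T\mathfrak m\rceil .
\]
The bullet is given the mass $|J_j|\mathsf f(t_*)/q$.

\emph{Guns.} In \emph{gun coordinates}, the origin is $x_Y(t)$, we write $x=(y,z)\in\R^{n-1}\times\R$ with $z$ along $\mathbf e$, and time is shifted so that $t_e=P$. This frame is inertial after $t_1$. The bullet is at $(0,Z(t))$. Here $Z=(t^2-P^2)/(2L)$ on $[0,P]$, $Z$ is constant before, and $Z=\mu(t-P)$ afterwards.

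Take the lines of Lemma \ref{lines} with $d=n-1$, $\gamma'=\gamma-2$, and $M=M(\gamma)$ so large that $k^{-M}\le w^{-2}$. For each of these lines the gun has $L^{30}$ drivers. A driver has parameters $(s,\xi)\in[0,P]\times[-1,1]$ and $(b,\omega)$ in a small fixed ball about $(b_l,e_{i(l)})$. Its path and mass are
\[
\big(rb+w\omega(t-s),\ Z(s)+rL\xi\big),\qquad 2Pr^{\gamma+1}wL^{-29}\,\mathsf c_l(s,\xi).
\]
Before $t_1$, all paths are continued by $\ddot x=-\nabla Q$. The weights $\mathsf c_l$ come from the next proposition, in which $g=\pi^{-n/2}e^{-|x|^2}1_{|x|\le\Lambda}$.

\begin{proposition}[Accelerating trap]\label{trap}
There are weights $0\le\mathsf c_l\lesssim1$, with $\mathsf c_l\sim1$ near $\xi=0$, with the following property. Let $\bar V=\mathbb E\sum m_\alpha(W*g)(\cdot-x_\alpha)$, summed over the drivers of a gun. In the region
\begin{equation}\label{reg}
-1\le t\le P+1,\qquad|y|\le2\Lambda,\qquad|z|\le2\Lambda L
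\end{equation}
we have
\[
|\bar V(t,y,Z(t)+z)-1_{[0,P]}(t)V_*(t,y,z)|\la w^{-2}+\langle wt\rangle^{-2}+\langle w(t-P)\rangle^{-2},
\]
where
\[
V_*=\frac12K^{S_1}(t)y\cdot y+\frac{z^2}{2L^2}-\frac zL+\mathcal R(t,y)+c(t),
\]
and $\mathcal R$ is $1$-periodic in $t$ with $|\mathcal R|\lesssim|y|^3/r$.
\end{proposition}

All masses are at most $(\Gamma T)^{-1}$, and each generation has polynomially many particles. A gun has mass $\la wLP=L^7/\Gamma$. Since $\gamma\ge24$ and $G^{23}\ge L^{15}$, the mass of a generation is
\begin{equation}\label{mass}
\la L^{37}+L^{12}\mathfrak m\la L^{37}+L^{17}G^{1-\gamma}a^\gamma\lesssim L^2a^\gamma .
\end{equation}

\emph{Tubes.} Let $\tau_\alpha(t)=|\int_{t'}^t\beta^{-2}|$. Here $t'$ is the time $s$ for a driver, and the time of the shot $[0,P]$ nearest to $t$ for a bullet. Put
\[
R_\alpha=k^{-2}\beta(r+w\tau_\alpha)+1_{\rm fired}\,\frac a{\Gamma G}\Big(\frac{\mu\tau_\alpha}D\Big)^2 .
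\]
For a driver, $\cT_\alpha(t)$ is the ball with center $x_\alpha(t)$ and radius $R_\alpha$. For a bullet, it is the ellipsoid obtained by lengthening the semi-axis along $\mathbf e$ to $R_\alpha+\Lambda^2L$. Dilates of tubes are taken about their centers. Finally let
\[
d_\alpha=a\beta\quad(\text{slow}),\qquad d_\alpha=A/G+r^{-4}\mu|t-t_*|\quad(\text{fired}).
\]

\begin{proposition}[General position]\label{gen}
The random parameters can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] If $\alpha$ is in generation $k$ and $\alpha'$ is in any other gun of any generation, then $\operatorname{dist}(3\cT_\alpha,3\cT_{\alpha'})\gtrsim d_\alpha/k$ whenever both are present.
\item[(ii)] Within a gun, $\operatorname{dist}(3\cT_\alpha,3\cT_{\alpha'})\gtrsim k^{-1}\beta(r+w\tau_\alpha+w\tau_{\alpha'})$ for $\alpha\ne\alpha'$.
\item[(iii)] In each gun, the sum whose expectation is $\bar V$ differs from $\bar V$ by at most $w^{-2}$ on \eqref{reg}. The drivers with $(s,z)$ in a rectangle of sides $w^{-1}$ and $1$ have mass $\la1$.
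\item[(iv)] In each train, the mass of the bullets with $t_*$ in any given interval is within $L^{-10}\mathfrak m$ of its expectation. For $\iota\le2$, $t\in J_{j-1}\cup J_j\cup J_{j+1}$ and $|x-X'|\le A'/r$, the sum $\sum m_\alpha\nabla^\iota W(x-x_\alpha)$ over the bullets is within $L^{-10}\mathfrak m(A')^{-\gamma-\iota}$ of its expectation.
\end{enumerate}
\end{proposition}

We fix such a choice.

\subsection{Second stage: The field seen by one packet}

\begin{definition}
A family $\rho=((\rho_\alpha),\rho_*)$ of real functions, with $\rho_\alpha\in C(I_k;L^1_{\rm loc})$ and $\rho_*\in C([t_0,0];L^1_{\rm loc})$, is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\rho_\alpha\ge0$ is supported in $\cT_\alpha$, and $\int\rho_\alpha\le m_\alpha+2^{-k}$. For $t\ge t_1$, also $\int\rho_\alpha\ge m_\alpha-2^{-k}$.
\item[(A2)] For each driver, $|t-s|\le1$ and $\psi\in C^4$,
\[
\Big|\int\psi(x-x_\alpha(t))\rho_\alpha\,dx-m_\alpha\int\psi g\Big|\le\big(\Gamma^{1/2}m_\alpha|t-s|^2+2^{-k}\big)\|\psi\|_{C^4}.
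\]
\item[(A3)] $\|\rho_*(t)\|_1\le|t|^\gamma$ in the original units.
\end{enumerate}
\end{definition}

We extend these functions by zero to earlier times. Let $\chi_\alpha$ be a cutoff adapted to $3\cT_\alpha$ and equal to $1$ on $2\cT_\alpha$. Put
\[
V_\alpha=\sum_{\alpha'\ne\alpha}W*\rho_{\alpha'}+W*((1-\chi_\alpha)\rho_*)=V^{\rm own}+V^{\rm ext},
\]
where $V^{\rm own}$ collects the terms from the gun of $\alpha$.

\begin{proposition}[Field estimates]\label{field}
Let $\rho$ be admissible and $\iota=1,2$. The following hold on $\cT_\alpha(t)$.
\begin{enumerate}
\item[(a)] For a driver, and for a bullet with $\tau_\alpha\ge\frac12$, $|\nabla^\iota V^{\rm own}|\la\beta^{-\gamma}(1+w\tau_\alpha)^{-3}$.
\item[(b)] While $\alpha$ is slow,
\[
|\nabla^\iota(V^{\rm ext}-Q)|\le\delta(t)\,a^{2-\iota}T^{-2}\beta^{-2-\iota},\qquad\int_{I_k}\delta\beta^{-2}dt\lesssim k\Lambda^{-2}T .
\]
If also $|t|\le TL^{-1/2}$, then $|\nabla V^{\rm ext}|\la L^{-5}$.
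\item[(c)] While $\alpha$ is fired, $|\nabla^\iota V^{\rm ext}|\la w^2a^2(a/G+\mu|t-t_*|)^{-2-\iota}$.
\item[(d)] For a bullet, $V_\alpha(t,y,Z(t)+z)=1_{[0,P]}V_*+\tilde c(t)+E$ on \eqref{reg}, with $\int\sup|E|\,dt\le k^{-1}$.
\end{enumerate}
\end{proposition}

\subsection{Third stage: Wave packets and the exact solution}

\begin{proposition}[Localized packets]\label{pack}
For admissible $\rho$ there are $\phi_\alpha\in C(I_k;H^\infty)$, supported in $\cT_\alpha$ and depending continuously on $\rho$, such that $|\phi_\alpha|^2$ satisfies (A1), (A2), and
\begin{equation}\label{norms}
\|\phi_\alpha\|_{\dot H^m}\lesssim(L^C/\beta)^m,\qquad\|\phi_\alpha\|^2_{2n/(n-\gamma)}\lesssim m_\alpha\beta^{-\gamma}.
\end{equation}
In the original units, $U=\sum\phi_\alpha$ belongs to $C([t_0,0);H^\infty)$, and
\[
F=\sum_\alpha\big(i\partial_t+\tfrac12\Delta-V_\alpha-W*|\phi_\alpha|^2\big)\phi_\alpha
\]
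satisfies $\|F(t)\|_{H^m}\le C_{m,N}|t|^N$ on $[t_0,0)$ for all $m,N$. The constants do not depend on $\rho$ or $j_0$.
\end{proposition}

\begin{proposition}[Removing the error]\label{err}
Write $\rho[\ve]=2\operatorname{Re}\bar U\ve+|\ve|^2$. In the original units, the equation
\begin{equation}\label{eeq}
i\ve_t+\tfrac12\Delta\ve=(W*|U+\ve|^2)\ve+\sum_\alpha\phi_\alpha\,W*(\chi_\alpha\rho[\ve])-F
\end{equation}
has a solution on $[t_0,0)$, depending continuously on $\rho$, with $\|\ve(t)\|_{H^m}\le C_{m,N}|t|^N$ for all $m,N$. Moreover $\rho[\ve]$ satisfies (A3).
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The admissible families form a closed convex subset of a countable product of Fr\'echet spaces. It contains $((m_\alpha g(\cdot-x_\alpha)),0)$. The map $\rho\mapsto((|\phi_\alpha|^2),\rho[\ve])$ sends this set continuously into itself. Its image is relatively compact, by the Sobolev bounds, the equations, and the theorems of Rellich and Arzel\`a--Ascoli. The Schauder--Tychonoff theorem gives a fixed point.

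At the fixed point let $u=U+\ve$. The tubes are disjoint, so for every $\alpha$
\[
W*|u|^2=V_\alpha+W*|\phi_\alpha|^2+W*(\chi_\alpha\rho[\ve]).
\]
Adding \eqref{eeq} to the equations of the packets shows that $u\in C([t_0,0);H^\infty)$ solves \eqref{eq2}.

We return to the original units. By \eqref{norms}, generation $k$ has $\dot H^s$ norm at most $k^{C_s}2^{-ks_c}\min(2^k,|t|^{-1/2})^s$. Summing in $k$ gives the upper bounds.

For the lower bound, take a nonempty generation with $4^{-k}$ comparable to $|t|$; such generations have bounded gaps. Each gun has mass at least $L^{-C}$, by Propositions \ref{trap} and \ref{gen}(iii). Hence $\|u(t)\|_{L^2(|x|\le k^C2^{-k})}\ge k^{-C}2^{-ks_c}$. Hardy's inequality gives the lower bound in \eqref{rate} for $s<n/2$. Interpolation with $\dot H^{s_c}$ gives it for larger $s$.

Finally, generation $k$ stays in $|x|\le k^C2^{-k/\log k}$, so only finitely many packets leave a given neighborhood of $0$. A translation in time finishes the proof.
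\end{proof}

\section{The drivers generate an accelerating trap}

We prove Proposition \ref{trap}. Let $g_r=r^ng(r\,\cdot)$ and
\[
\Psi_l(\eta,\sigma,\sigma')=\mathbb E_{b,\omega}(W*g_r)(\eta-b-\sigma\omega,\sigma'),\qquad\hat\Phi_l=\iint\Psi_l\,d\sigma d\sigma'.
\]
For small $\eta$, all $\eta$-derivatives of $\Psi_l$ are $O((1+|\sigma|+|\sigma'|)^{-\gamma})$, and $\hat\Phi_l$ is close to a fixed multiple of $\Phi_l$. A change of variables gives
\begin{equation}\label{Vbar}
r^{-2}\bar V(t,r\eta,Z(t)+rL\xi)=\sum_l\iint1_{[0,P]}(s)\,\mathsf c_l(s,\xi')\Psi_l(\eta,\sigma,\sigma')\,d\sigma d\sigma',
\end{equation}
where
\[
s=t-\frac{r\sigma}w,\qquad\xi'=\xi+\frac{Z(t)-Z(s)}{rL}-\frac{\sigma'}L .
\]
For $t\notin[0,P]$, the decay of $\Psi_l$ gives the claim. For $t\in[0,P]$, it lets us replace $1_{[0,P]}(s)$ by $1_{|s-t|\le1}$, and $Z$ by the parabola, within the stated error.

Let $\mathcal A\mathsf c(t,\xi)$ be the $M$-jet at $\eta=0$ of the right side of \eqref{Vbar} after these replacements. Let $\mathcal A_0\mathsf c(t,\xi)$ be the $M$-jet of $\sum\mathsf c_l(t,\xi)\hat\Phi_l$. For $|t|\le2P$, the differences $s-t$ and $\xi'-\xi$ and all their derivatives in $(t,\xi)$ are $O((|\sigma|+|\sigma'|)/\Gamma)$, because $\mu/(wL)=1/\Gamma$. Therefore
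\begin{equation}\label{neu}
\|(\mathcal A-\mathcal A_0)\mathsf c\|_{C^m}\lesssim\Gamma^{-1}\|\mathsf c\|_{C^{m+1}},
\end{equation}
where the time interval on the left is shortened by $1$ at each end.

By Lemmas \ref{lines} and \ref{hill}, the matrix $\mathcal A_0$ has a bounded right inverse $\mathcal A_0^{-1}$. There are also smooth periodic $\mathsf c^*_l(t)$, bounded between positive constants, such that $\sum\mathsf c_l^*\hat\Phi_l$ has gradient $0$ and Hessian $K^{S_1}(t)$ at $0$. We aim at the jet
\[
\mathcal J=\mathcal A_0\mathsf c^*(t)+(\tfrac12\xi^2-\xi/r)\mathbf 1,
\]
where $\mathbf 1$ is the jet of the constant function.

Take fixed cutoffs $\chi_0,\dots,\chi_{M+1}$ in $\xi$, supported in $[-1,1]$ and equal to $1$ near $0$. Let each equal $1$ on the support of the next, and let $\chi_1$ have small support. Put
\[
\mathsf c^{0}=\chi_0\mathsf c^*,\qquad\mathsf c^{i}=\mathsf c^{i-1}+\chi_i\mathcal A_0^{-1}(\mathcal J-\mathcal A\mathsf c^{i-1}).
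\]
By \eqref{neu} and induction, $\mathcal J-\mathcal A\mathsf c^i$ is $\lesssim\Gamma^{-i}$ in every $C^m$ on $\{\chi_i=1\}$. The total correction is uniformly small and supported in $\{\chi_0=1\}$, so $\mathsf c=\mathsf c^{M+1}$ is nonnegative.

On \eqref{reg} we have $|\eta|,|\xi|\le1/k$, so the Taylor remainder in $\eta$ is $\lesssim k^{-M}\le w^{-2}$. The proposition follows with
\[
V_*=r^2\sum_l\mathsf c_l^*(t)\hat\Phi_l(y/r)+\frac{z^2}{2L^2}-\frac zL.\qquad\qed
\]

\section{High dimension implies separation}

We prove Proposition \ref{gen}. The basic fact is that the number of events is polynomial, with an exponent independent of $n$, while each has probability $\lesssim k^{1-n}$.

A gun has length $\lesssim wT/\Gamma^2$. Solving $\ddot x=-\nabla Q$, we find for $t\le t_1$
\begin{equation}\label{back}
x_\alpha(t)-x_Y(t)=wB(t)\Big(\int_s^tB^{-2}\Big)B(s)\omega+O(\beta w\tau_\alpha/\Gamma),
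\end{equation}
with $\omega=0$ for a bullet. In particular slow particles always satisfy $|x_\alpha-x_Y|\lesssim ka\beta/\Lambda$.

(i) We claim that for fixed $t$ and $x$,
\begin{equation}\label{small}
\mathbb P\big(|x_\alpha(t)-x|\le2d_\alpha/k\big)\lesssim k^{1-n}.
\end{equation}
For a slow particle this follows from the randomness of $Y$. For a fired one, fix $t_*$. If $r^{-4}\mu|t-t_*|\le A/G$, the map $b\mapsto x_*+(t-t_*)v$ has derivative $A'(I+o(1))$, and we use the randomness of $b$. Otherwise we use $Y$ again: the vector $\mathbf e$ has density $\lesssim r^{4(n-1)}$ on the sphere, and $|v-\mu\mathbf e|\la w$.

Apply \eqref{small} with $x=0$, and with $x=x_{\alpha'}(t)$ for each particle $\alpha'$ in another gun of a generation $k'\le k^2$. These positions are independent of $x_\alpha$. All these particles have speeds at most $L^C|t|^{-1/2}$, and $\log\beta\le k$. So a polynomial number of times suffices to control all of $I_k$. The generations $k'>k^2$ stay within distance $1$ of the origin. Hence, outside an event of probability $\lesssim L^Ck^{1-n}$, every $\alpha$ of generation $k$ stays at distance at least $d_\alpha/k$ from all particles of other guns. For $n$ and then $j_0$ large, the sum of these probabilities over $k$ is small. Since $\operatorname{diam}\cT_\alpha=o(d_\alpha/k)$, and likewise for $\alpha'$, (i) follows.

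(ii) For two drivers, argue in the same way with the randomness of $(b,\omega)$, using \eqref{back} for $t\le t_1$. For the bullet $\alpha$ and a driver $\alpha'$ the bound is deterministic. We have $\tau_\alpha\le\tau_{\alpha'}$, and for $t\le t_1$ we use \eqref{back}. For $t\ge t_1$ the driver has $|y|\gtrsim r+w\tau_{\alpha'}$. The second term of $R_\alpha$ matters only when $\tau_\alpha\ge1$, and then the axial distance is $\gtrsim\mu\tau_\alpha$, which is much larger than the tube of the bullet.

(iii), (iv) By Hoeffding's inequality, an average of at least $L^{30}$ independent variables bounded by $1$ deviates from its mean by more than $L^{-14}$ with probability at most $2e^{-L^2/2}$. Apply this to the masses times the functions in question, recalling that the number of drivers times their maximal mass is $\la L^7$. The kernels are evaluated away from their singularities, so nets of $L^{C(n,\gamma)}$ points, intervals and rectangles suffice. The expected mass of a rectangle in (iii) is $\lesssim r^\gamma$. \qed

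\section{Separation implies the field estimates}

We prove Proposition \ref{field}. The terms $2^{-k}$ in (A1) and (A2) are harmless, as the number of particles is polynomial. By (A3), the mass of $\rho_*$ in the units of generation $k$ is at most $4^{-k/\log k}T^\gamma\beta^{\gamma-2}$. It therefore contributes at most $L^{-100}\beta^{-2-\iota}$ to $\nabla^\iota V_\alpha$, and we discard it.

\subsection{The gun of the packet}

If $\tau_\alpha\ge\frac12$, Proposition \ref{gen}(ii) bounds $|\nabla^\iota V^{\rm own}|$ by $\la L^7(\beta w\tau_\alpha)^{-\gamma}$, which suffices. If $\alpha$ is a driver with $\tau_\alpha\le\frac12$, a driver with parameters $(s',z')$ is at distance $\ga1+w\tau_\alpha+w|t-s'|+|z-z'|$. Summing over the rectangles of Proposition \ref{gen}(iii) gives $\la(1+w\tau_\alpha)^{1-\gamma}$. The bullet contributes less. This proves (a).

\subsection{Other guns}

Lengths and masses of generation $k'$ carry the factors $h$ and $h^{\gamma-2}$, where $h=\lambda_{k'}/\lambda_k$. The sums over $k'$ below decay geometrically on both sides of an index in $[k/(2\log k),2k]$. The parameters are powers of the index. We may thus replace those of $k'$ by those of $k$, at the cost of logarithms.

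\emph{Slow sources.} These are at distance $\ga\max(ah,d_\alpha)$. By \eqref{mass} they contribute
\begin{equation}\label{slow}
\la L^2a^\gamma\sum_{k'}h^{\gamma-2}\max(ah,d_\alpha)^{-\gamma-\iota}\la L^2a^2d_\alpha^{-2-\iota}.
\end{equation}
For slow $\alpha$ this is $\la L^{-5}a^{1-\iota}\beta^{-2-\iota}$. Since $a/T^2\ge L^{-3}$, it is acceptable in both parts of (b).

\emph{Fired sources.} Put $\ell=ah/G$ and $\mu'=\mu/h$. A fired bullet of generation $k'$ satisfies
\begin{equation}\label{pos}
\big||x_{\alpha'}(t)|-\mu'|t-t_*|\big|\la\ell .
\end{equation}
By Proposition \ref{gen}(iv), those in a ball of radius $R\ge\ell$ therefore have mass $\la w^2a^2\ell^{\gamma-3}R$. They are at distance $\ga\max(\ell,d_\alpha)$ from $\cT_\alpha$. A dyadic decomposition bounds their contribution by
\begin{equation}\label{fast}
\la w^2a^2\ell^{\gamma-3}\max(\ell,d_\alpha)^{1-\gamma-\iota}.
\end{equation}
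Summing over $k'$ and adding \eqref{slow}, we obtain (c).

\subsection{Fired sources acting on a slow packet}

Call a train \emph{active} if $t\in J_{j-1}\cup J_j\cup J_{j+1}$. To finish (b) we distinguish four cases.

\emph{Case 1: inactive trains.} By \eqref{pos} their fired bullets are at distance $\ga\nu\ell$ from the origin. Since $|x_\alpha|\la a\beta$, they are at distance $\ga\max(a\beta,\nu\ell)$ from $\cT_\alpha$. They contribute
\[
\la\sum_{k'}\nu w^2a^2\ell^{\gamma-2}\max(a\beta,\nu\ell)^{-\gamma-\iota}\la\nu^{3-\gamma}w^2a^{-\iota}\beta^{-2-\iota}.
\]
As $\nu^3\ge L$, this is less than \eqref{slow}.

\emph{Case 2: active trains, $|t|\le T/\Gamma^2$.} Here $\ell\sim a(|t|/T)^{1/2}$, so \eqref{fast} is $\la w^2a^{-\iota}(|t|/T)^{10}$. This adds at most $1/\Gamma$ to $\delta$. For $|t|\le TL^{-1/2}$ it is less than \eqref{slow}. The second part of (b) is now proved.

\emph{Case 3: active trains with a target $k''\ne k$, and $|t|\ge T/\Gamma^2$.} There are $\lesssim k$ of these, and their generation $k'$ is smaller than $k$ and $k''$. Let $X''$ and $A\beta''$ be the quantities $X$ and $A\beta$ of the target, in our units. A bullet is at
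\[
X''(t_*)-\mu'(t-t_*)\theta_{k'}+O(r^{-1/2})\big(|X''|+\mu'|t-t_*|\big).
\]
By \eqref{dir}, its distance from $\cT_\alpha$ is $\gtrsim k^{-1}(D\beta+D\beta''+\mu'|t-t_*|)$. The flux is $\lesssim\mu'(A\beta'')^{\gamma-3}(rA^2/T)^2$. Integrating in $t_*$ with Proposition \ref{gen}(iv), we bound the total force by
\[
\lesssim k^{\gamma+2}r^{2-\gamma}AT^{-2}\beta^{-3}=k^{\gamma+2}r^{5-\gamma}aT^{-2}\beta^{-3}.
\]
The Hessian gains a factor $(a\beta)^{-1}$. This adds at most $1/r$ to $\delta$.

\emph{Case 4: active trains with target $k$.} Write $x=X+A\beta\eta$, so that $|\eta|\lesssim r^{-3}$. We measure errors in $C^2_\eta$, relative to $(rA/T\beta)^2$. Replacing each bullet by a point mass costs $\la1/\Gamma$, by (A1) and the size of its tube. So does passing to the expectation
\[
\int\mathsf f(t_*)\,\mathbb E\,W\big(x-x_*-(t-t_*)v\big)\,dt_* .
\]
Substitute $t-t_*=A\beta\sigma/\mu'$. The integrand decays like $\langle\sigma\rangle^{-\gamma}$. Freezing $X,\beta,c_l$ at time $t$ and replacing $v/\mu'$ by $-\mathbf e_Y$ changes it by $\la\nu^{-1}\langle\sigma\rangle^{1-\gamma}$. So the sum over the trains is
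\[
\Big(\frac{rA}{T\beta}\Big)^2\Big[1_{I_k^c}(t)\sum_lc_l(t)\tilde\Phi_l(\eta)+\mathrm{err}\Big],\qquad
\|\mathrm{err}\|_{C^2}\la\frac1\Gamma+\sum_{t'}\Big\langle\frac{\nu(t-t')}{t'}\Big\rangle^{-2},
\]
where $t'$ runs over the endpoints of the active intervals $J_j\cap I_k^c$. By the choice of $c_l$, the main term equals $Q$ up to a function of $t$ and a cubic remainder in $\eta$. The remainder adds $\lesssim r^2\cdot r^{-3}$ to $\delta$. Each of the $\lesssim k$ endpoints adds $\la T/\nu$ to $\int\delta\beta^{-2}$. This proves (b).

\subsection{The bullet inside its gun}

By (b), $V^{\rm ext}$ oscillates by $\la L^{-4}=w^{-2}$ over \eqref{reg} at each time. The drivers with $|t-s|\ge1$ contribute $\la L^7w^{-\gamma}$, with either density $\rho_{\alpha'}$ or $m_{\alpha'}g$. For the others, (A2) and Proposition \ref{gen}(iii) bound the difference between the two potentials by
\[
\la\Gamma^{1/2}\sum_{\alpha'}m_{\alpha'}|t-s'|^2\big(1+w|t-s'|+|Z(t)+z-z'|\big)^{-\gamma}\la\Gamma^{1/2}w^{-2}.
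\]
Propositions \ref{trap} and \ref{gen}(iii) now give $\int\sup|E|\,dt\la\Gamma^{1/2}Pw^{-2}+w^{-1}\la\Gamma^{-1/2}$. This is (d). \qed

\section{The field estimates imply localization}

We prove Proposition \ref{pack}. We drop the index $\alpha$ from $\tau_\alpha$ and first construct a profile of unit mass.

Let $\chi$ be a Gevrey cutoff of order $2$, equal to $1$ on the unit ball and supported in its double. We will use the following remark. Suppose $E$ is holomorphic and bounded by $2^{Ck}$ within complex distance $\Lambda$ of the support of a dilate $\tilde\chi$ of $\chi$, with all scales at least $\Lambda$. Then the derivatives of $\tilde\chi E$ of order $m$ are at most $2^{Ck}(Cm^2/\Lambda)^m$. Taking $m=\lfloor c\sqrt\Lambda\rfloor$ shows that
\begin{equation}\label{gev}
(1-P_{\le1})(\tilde\chi E)\ \text{ is negligible, with all its derivatives.}
\end{equation}
This applies to $\mathcal R$. It also applies to $V_\alpha$, whose sources have mass at most $2^{Ck}$ and lie at distance at least $R_\alpha$ from $\cT_\alpha$.

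\subsection{Drivers, and bullets outside the gun}\label{outside}

For a driver we start at time $s$ from the Gaussian $\pi^{-n/4}e^{-|x|^2/2}$ in its rest frame, and solve in both directions. Put $\varrho_0=1$. For a bullet we solve backward from gun time $-1$ and forward from $P+1$, with data supplied by Section \ref{inside}. Put $\varrho_0=L$. In all cases the data $\psi_0$ satisfy, in the rest frame,
\begin{equation}\label{data}
\|e^{\cL}\psi_0\|_2\lesssim1\quad\text{for }\cL=\mathsf a\cdot x+\mathsf b\cdot p,\quad\mathsf a,\mathsf b\in\R^n,\quad\varrho_0|\mathsf a|+|\mathsf b|\le c .
\end{equation}
Let $\varrho=\varrho_0+\tau$ and $E=V_\alpha-Q$.

\emph{The center.} Let $\tilde x$ solve $\ddot{\tilde x}=-\nabla V_\alpha(t,\tilde x)$, with the position and velocity of $x_\alpha$ at the starting time. Writing $\tilde x-x_\alpha=B\zeta$, we have $(B^2\dot\zeta)^{\textstyle\cdot}=-B\nabla E$. For a slow particle, (a) and (b) give $|\tilde x-x_\alpha|\lesssim\beta\tau\,kw/\Lambda$. For a fired one, $V^{\rm own}$ contributes $O(\tau)$. By (c), $V^{\rm ext}$ contributes $\la\tau^2w^2/a$ while $\mu\tau\le D/2$, and afterwards
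\[
\la\int\frac{(|t_*|+|t'-t_*|)\,w^2a^2}{(a/G+\mu|t'-t_*|)^3}\,dt'\la\frac a{\nu G}.
\]
A continuity argument thus gives, in every case,
\begin{equation}\label{intube}
|\tilde x-x_\alpha|+\Lambda\beta\varrho=o(R_\alpha).
\end{equation}
Furthermore
\begin{equation}\label{tidal}
\int\Lambda\varrho\beta^2\sup_{\cT_\alpha}|\nabla^2E|\,dt\le k^{-1}.
\end{equation}
Indeed, (a) contributes $\la1/w$. In (b) we have $\varrho\lesssim kT$, which gives $\lesssim k^2/\Lambda$. In (c) we have $\varrho\la a/\mu$, which gives $\la w^2G^3/\mu^2=\Gamma^{-2}$.

\emph{The profile.} We use the lens transform
\[
\psi=e^{iS}(\det B)^{-1/2}\varphi(t,y),\quad x=\tilde x+By,\quad S=\dot{\tilde x}\cdot By+\tfrac12B\dot By\cdot y+\tilde S(t).
\]
For a suitable $\tilde S$, the equation $i\psi_t+\frac12\Delta\psi=(V_\alpha+m_\alpha W*|\psi|^2)\psi$ becomes
\begin{equation}\label{lens}
i\varphi_t=\tfrac12|B^{-1}p|^2\varphi+\tilde E\varphi+m_\alpha(W_B*|\varphi|^2)\varphi .
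\end{equation}
Here $W_B=W(B\,\cdot)$, and $\tilde E$ is $E(t,\tilde x+By)$ minus its first order Taylor polynomial at $y=0$.

Let $\varphi$ solve \eqref{lens} with two truncations. We replace $\tilde E$ by $E^\flat=P_{\le1}(\chi(y/\Lambda\varrho)\tilde E)$. We replace $W_B$ by the kernel $W^\flat$ obtained by restricting its Fourier transform to $|\xi|\le\Lambda$. By \eqref{tidal} and $m_\alpha\le(\Gamma T)^{-1}$,
\[
\int\|\nabla E^\flat\|_\infty dt\lesssim k^{-1},\qquad\int m_\alpha\|W^\flat\|_\infty dt\lesssim m_\alpha\int(\Lambda/\beta)^\gamma dt\la\Gamma^{-1}.
\]

Let $\cL=\mathsf a\cdot y+\mathsf b(t)\cdot p$, with $\dot{\mathsf b}=-B^{-2}\mathsf a$ and $|\mathsf b|\le c$. It commutes with $i\partial_t-\frac12|B^{-1}p|^2$. Put $\varphi_\pm=e^{\pm\cL}\varphi$. Conjugation by $e^{\pm\cL}$ turns the two potentials into $E^\flat(y\mp i\mathsf b)$ and $m_\alpha W^\flat*(\varphi_\pm\overline{\varphi_\mp})$. So $(\varphi_+,\varphi_-)$ solves a system which is locally well-posed in $L^2\times L^2$; the identity $\varphi_\pm=e^{\pm\cL}\varphi$ holds for each Picard iterate. Bernstein's inequality gives $|\operatorname{Im}E^\flat(y\mp i\mathsf b)|\lesssim\|\nabla E^\flat\|_\infty$. Hence
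\[
\Big|\frac d{dt}\|\varphi_\pm\|_2\Big|\lesssim\big(\|\nabla E^\flat\|_\infty+m_\alpha\|W^\flat\|_\infty\|\varphi_+\|_2\|\varphi_-\|_2\big)\|\varphi_\pm\|_2 .
\]
At the starting time $|\dot B|\lesssim r/T=o(1/L)$, so \eqref{data} survives the lens transform, with a smaller $c$. Therefore $\|\varphi_\pm\|_2\lesssim1$. Take first $\mathsf a=0$. Then, for a given $t$, take $\mathsf b(t)=0$ and $|\mathsf a|\le c/\varrho(t)$. We obtain
\begin{equation}\label{exp}
\|e^{c|p|}\varphi\|_2+\|e^{c|y|/\varrho}\varphi\|_2\lesssim1 .
\end{equation}
By interpolation, $\varphi$ is negligible in every $H^m$ on $|y|\ge\Lambda\varrho/10$. Also the Fourier transform of $|\varphi|^2$ is $\lesssim e^{-c|\xi|}$. Together with \eqref{gev}, this shows that both truncations cause negligible errors in every $H^m$ on the tube.

\subsection{The bullet inside the gun}\label{inside}

We pass to the frame of $Z(t)$, for $-1\le t\le P+1$. The inertial potential $\ddot Zz$ cancels the term $-z/L$ of $V_*$. After removing a phase, the Hamiltonian is
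\[
H_0+1_{[0,P]}\mathcal R+E+m_\alpha W*|\varphi|^2,\qquad H_0=\tfrac12|p|^2+\tfrac121_{[0,P]}\big(K^{S_1}y\cdot y+z^2/L^2\big),
\]
with $E$ as in (d). The term $\mathcal R$ is not small in $L^1_t$, and we must use its periodicity.

We use coherent states and metaplectic operators as in \cite{F}. Let $\cN$ be the number operator of the standard oscillator in $y$. Let $\cM(t)=\cM_y\otimes\cM_z$ be the propagator of $H_0$, composed on the right with a fixed metaplectic operator. By Lemma \ref{hill}, we can choose the latter so that $\cM_y(t+1)=\cM_y(t)e^{-i\vartheta\cN}$ during the shot, up to a scalar. In $z$ we choose the dilation by $\sqrt L$. If $(x,p)$ is the image of $\zeta=(\zeta_y,\zeta_z)\in\R^{2n}$ under the symplectic map of $\cM(t)$, then uniformly in $t$
\begin{equation}\label{equiv}
|\zeta|_*:=|\zeta_y|+L^{-1/2}|\zeta_z|\quad\text{is comparable to}\quad|y|+|z|/L+|p| .
\end{equation}

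Let $\mathcal W_\zeta$ be the Weyl translations and $g_\zeta$ the standard coherent states. Define
\[
\|f\|_{\cX}^2=(2\pi)^{-n}\int|\langle f,g_\zeta\rangle|^2e^{2|\zeta|_*}d\zeta,\qquad\cX=\cX_y\otimes\cX_z .
\]
This norm has four properties.
\begin{enumerate}
\item[(X1)] $\|\mathcal W_\zeta f\|_\cX\le e^{|\zeta|_*}\|f\|_\cX$ and $|\langle\mathcal W_\zeta f,f\rangle|\le e^{-|\zeta|_*}\|f\|_\cX^2$. Both follow from the triangle inequality for $|\cdot|_*$.
\item[(X2)] If $V$ has frequencies in $|\xi|\le2$, then $\|\cM^{-1}V\cM\|_{\cX\to\cX}\lesssim\|V\|_\infty$. Indeed, $\langle f,g_\zeta\rangle$ is a windowed Fourier transform of $\cM f$. For each position of the window, $V$ is bounded on $L^2$ and moves frequencies by at most $2$. By \eqref{equiv} this changes the weight by a bounded factor.
\item[(X3)] The eigenspaces $\{\cN=l\}$ are orthogonal in $\cX_y$. On each of them the norm is a multiple of the $L^2$ norm, by a factor at least $e^{c\sqrt l}$. This is seen in polar coordinates in the Bargmann representation.
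\item[(X4)] $\|e^{\cL}f\|_2\le\|f\|_\cX$ for every real linear symbol with $|\cL(\zeta)|\le|\zeta|_*$. Indeed, the law of $\cL$ under $(2\pi)^{-n}|\langle f,g_\zeta\rangle|^2d\zeta$ is its spectral measure convolved with a centered Gaussian.
\end{enumerate}

Let $\Pi=1_{\cN\le\Lambda^2}$ and $\mathcal R^\flat=P_{\le1}(\chi(y/\Lambda)\mathcal R)$.

\begin{lemma}\label{floq}
The propagator $\mathcal V(t,t')$ of $1_{[0,P]}\Pi\cM^{-1}\mathcal R^\flat\cM\Pi$ is bounded on $\cX$, uniformly in $t,t'$ and $k$.
\end{lemma}

\begin{proof}
It acts only in $y$, and trivially off the range of $\Pi$. By (X2) its generator has norm $\lesssim\Lambda^3/r$. By periodicity, $\mathcal V(j,0)=e^{ij\vartheta\cN}\mathcal U^j$ for integers $0\le j\le P$, where $\mathcal U=e^{-i\vartheta\cN}\mathcal V(1,0)$. So it suffices to bound all integer powers of $\mathcal U$ on the range of $\Pi$.

There $e^{-i\vartheta\cN}$ is unitary in both $L^2$ and $\cX_y$, by (X3). Its eigenvalues are $c\Lambda^{-4}$-separated. Call its eigenprojections $\Pi_l$. The corresponding Riesz projections $\Pi_l'$ of $\mathcal U$ satisfy $\|\Pi'_l-\Pi_l\|\lesssim\Lambda^7/r$ in both norms. Hence $\mathcal S=\sum_l\Pi_l\Pi'_l$ satisfies $\|\mathcal S-1\|\lesssim\Lambda^9/r=o(1)$ in both norms, and $\mathcal S\Pi_l'=\Pi_l\mathcal S$. Thus $\mathcal S\mathcal U^j\mathcal S^{-1}$ commutes with every $\Pi_l$. By (X3) its norm on $\cX_y$ equals its norm on $L^2$. The latter is at most $2$, since $\mathcal U$ is unitary.
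\end{proof}

Put $E^\flat=P_{\le1}(\chi(y/\Lambda,z/\Lambda L)E)$, and truncate $W$ to $W^\flat$ as before. Let $\varphi=\cM f$, where $f(-1)=g_0$ and
\[
if_t=1_{[0,P]}\Pi\cM^{-1}\mathcal R^\flat\cM\Pi f+\cM^{-1}\big(E^\flat+m_\alpha W^\flat*|\varphi|^2\big)\cM f .
\]
Expand the last potential in plane waves, which $\cM$ conjugates to Weyl translations. By (X1) its operator norm is $\lesssim m_\alpha\Lambda^\gamma\|f\|_\cX^2$. Lemma \ref{floq} and (X2) give
\[
\|f(t)\|_\cX\lesssim1+\int_{-1}^t\big(\|E^\flat\|_\infty+m_\alpha\Lambda^\gamma\|f\|_\cX^2\big)\|f\|_\cX\,dt'.
\]
By (d) and $m_\alpha P\le1/L$, it follows that $\|f\|_\cX\lesssim1$.

Now (X4) and \eqref{equiv} give \eqref{data} at both ends. They also show that $\varphi$ is $\lesssim1$ in every $H^m$, and negligible in every $H^m$ on $|(y,z/L)|\ge\Lambda$. By (X3), $(1-\Pi)f$ and $(1-\Pi)\cM^{-1}\mathcal R^\flat\cM\Pi f$ are negligible in $L^2$. By interpolation their images under $\cM$ are negligible in every $H^m$. So again all truncations cause negligible errors.

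\subsection{Flatness at the blow-up time}

We modify the profile of Section \ref{outside} on the last unit of time $[-1,0]$. Let $\tilde\varphi$ solve \eqref{lens} there, with the potential $\chi(y/\Lambda\varrho)\tilde E$, the full kernel, and $\tilde\varphi(0)=\chi(8y/\Lambda\varrho)\varphi(0)$. All derivatives of positive order of this potential are $O(1)$ in $L^1_tL^\infty_y$, by \eqref{gev} and \eqref{tidal}. Energy estimates show that $\tilde\varphi-\varphi$ is negligible in every $H^m$.

On $O=\{|y|>\Lambda\varrho(0)/3\}$ we have $\tilde\varphi(0)=0$, so the equation gives
\[
\|\tilde\varphi(t)\|_{H^m(O)}\lesssim2^{Ck}\int_t^0\|\tilde\varphi\|_{H^{m+2}(O)}dt'.
\]
Iterating, we see that $|t|^{-N}\|\tilde\varphi(t)\|_{H^m(O)}$ is negligible for all $m,N$. We pass from $\varphi$ to $\tilde\varphi$ by a smooth partition of unity on $[-1,-\frac12]$.

Undo the changes of variables. Multiply by $\sqrt{m_\alpha}$, and by a cutoff adapted to $\cT_\alpha$ and equal to $1$ on $\frac12\cT_\alpha$. By \eqref{intube} and the preceding estimates, the result solves the equation of the packet up to an error whose $H^m$ norm is a negligible multiple of $\min(1,|t|)^N$. Changing units and summing over a generation cost only factors $2^{C_{m,N}k}$. So the sum of all these errors obeys the bound claimed for $F$.

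Finally multiply by $\kappa(4^{k/\log k}|t|)$, with $t$ in the original units. Here $0\le\kappa\le1$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. This defines $\phi_\alpha$, and makes $U$ continuous on $[t_0,0)$. The new error occurs only when $|t|$ is comparable to $4^{-k/\log k}$. For the whole generation its $H^m$ norm is at most $C_m2^{-k}|t|^{-C_m}\le C_{m,N}2^{-k/2}|t|^N$, which is acceptable.

The truncated equations conserve mass, so (A1) holds. The bounds \eqref{norms} follow from \eqref{exp}, its analogue in the gun, and Sobolev's inequality, since the phases have gradients at most $L^C/\beta$ on the tube.

For (A2), work in the rest frame of the driver with $|t-s|\le1$. The normalized packet $\phi$ is $\lesssim1$ in $H^1$. Its total potential $V$ has $|\nabla V|\la1$, by (a) and (b). Up to negligible errors in the integrated form,
\[
\frac{d^2}{dt^2}\int\psi|\phi|^2=\int\nabla^2\psi(\nabla\phi,\nabla\bar\phi)-\big(\tfrac14\Delta^2\psi+\nabla\psi\cdot\nabla V\big)|\phi|^2,
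\]
and the right side is $\la\|\psi\|_{C^4}$ in absolute value. The first derivative vanishes at $t=s$, because the initial Gaussian is real. This gives (A2).

If admissible families converge, then $V_\alpha$ converges uniformly on the tube, with all spatial derivatives. Indeed its sources stay away from the tube, the late generations have uniformly small mass, and $W$ decays. Each step above solves a well-posed Cauchy problem with coefficients depending continuously on $V_\alpha$. So $\phi_\alpha$ and its error depend continuously on $\rho$. \qed

\section{Removing the error}

We prove Proposition \ref{err}, in the original units. By \eqref{norms} and the size of the tubes,
\[
\sum_\alpha\|\phi_\alpha\|_{H^m}\|\chi_\alpha\|_{C^m}\le C_m|t|^{-C_m}.
\]
Let $b(t)=\sup_\alpha\|\phi_\alpha(t)\|^2_{2n/(n-\gamma)}$. The time integral of this squared norm is scale invariant. So \eqref{norms} gives $\int b\,dt\le\sum_k\Gamma_k^{-1/2}\le1$.

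Since $\chi_\alpha U=\phi_\alpha$, the part of the sum in \eqref{eeq} which is linear in $\ve$ is diagonal. The Hardy--Littlewood--Sobolev inequality and the disjointness of the tubes give
\[
\Big\|\sum_\alpha\phi_\alpha W*(2\operatorname{Re}\bar\phi_\alpha\ve)\Big\|_2^2\le Cb^2\sum_\alpha\|\ve\|^2_{L^2(\cT_\alpha)}\le Cb^2\|\ve\|_2^2 .
\]
The large potential $W*|U+\ve|^2$ is real, so it does not enter the $L^2$ estimate. With $m_0=n+2$ we get
\begin{equation}\label{l2}
\Big|\frac d{dt}\|\ve\|_2\Big|\le C\big(b+|t|^{-C}\|\ve\|_{H^{m_0}}\big)\|\ve\|_2+\|F\|_2 .
\end{equation}
For $n>2\gamma+2$ we have $\nabla W\in L^2_{\rm loc}$, and hence $\|W*f\|_{C^m}\le C_m(\|f\|_1+\|f\|_{H^{m-1}})$. Commuting derivatives with the real potential, we obtain for $m\ge m_0$
\begin{equation}\label{hm}
\Big|\frac d{dt}\|\ve\|_{H^m}\Big|\le C_m|t|^{-C_m}(1+\|\ve\|_{H^{m-1}})^2\|\ve\|_{H^{m-1}}+\|F\|_{H^m}.
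\end{equation}

Solve \eqref{eeq} backward from $\ve(t')=0$, for $t'<0$. Assume as a bootstrap hypothesis that $\|\ve\|_{H^{m_0}}\le|t|^C$, with $C$ as in \eqref{l2}. Then \eqref{l2} gives $\|\ve\|_2\le C_N|t|^N$ for all $N$. Interpolation gives the same in $H^{m_0-1}$, and \eqref{hm} gives it in $H^{m_0}$. The constants do not depend on $j_0$ or $t'$. So for large $j_0$ the bootstrap closes on $[t_0,t']$. Induction on $m$ in \eqref{hm} gives all the stated bounds.

The difference of two such solutions obeys the analogue of \eqref{l2} without $F$, with an integrable coefficient. Hence the solutions converge as $t'\uparrow0$. For two admissible families, the same estimate holds on $[t_0,t']$ with source terms controlled by the differences of the packets and of $F$. Letting the families converge, and then $t'\uparrow0$, proves continuous dependence.

Finally, $\|\rho[\ve]\|_1\le C\|\ve\|_2\le C|t|^{\gamma+1}\le|t|^\gamma$ for large $j_0$. This is (A3). The proof of Proposition \ref{err}, and with it that of Theorem \ref{main}, is complete. \qed

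\end{document}
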